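\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[width=16cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Bb}{\mathbb B}
\newcommand{\db}{\overline\partial}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Spectral and Bergman kernels at the bottom of the spectrum]
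{On the passage from spectral kernels to Bergman kernels on complex manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an arbitrary open subset of an $n$-dimensional Hermitian manifold, and let $p$ be a smooth boundary point with non-degenerate Levi form. We prove that near $p$ the spectral kernel of the $\db$-Neumann Laplacian for the interval $[0,\lambda]$ has the expansion found by Hsiao and Marinescu, with a remainder $O(|\log\lambda|^{n+1})$ as $\lambda\to0$. The exponent is optimal. We then show that the Bergman kernel has this expansion if and only if a logarithmic stability estimate holds near $p$. For domains in $\C^n$ and degree zero, we express the criterion in terms of analytic continuation. Pseudoconvexity cannot replace the criterion: we construct a Stein domain with real analytic boundary in a projective manifold for which Fefferman's expansion fails at every strictly pseudoconvex point.
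\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Let $M$ be an open subset of a complex manifold $M'$ of dimension $n\geq2$. Suppose that near a point $p$ its boundary $X$ is smooth and has non-degenerate Levi form with $q$ negative eigenvalues. Then $q$ is the only degree in which the $\db$-Neumann problem is not subelliptic at $p$. One would like to know the singularity at $p$ of the Bergman projection $B^{(q)}$ onto the harmonic $(0,q)$-forms.

For $q=0$ the leading term was found by H\"ormander \cite{Ho65} under a closed range hypothesis. The complete expansion on strictly pseudoconvex domains is due to Fefferman \cite{Fe74} and to Boutet de Monvel and Sj\"ostrand \cite{BS76}. It was localized to strictly pseudoconvex points of bounded pseudoconvex domains in $\C^n$ by Engli\v s \cite{En01}. Hsiao, Huang and Li \cite{HHL} recently removed the boundedness assumption; both works also treat points of finite type. For $q>0$ the problem was studied, again with closed range hypotheses, by H\"ormander \cite{Ho04} and Hsiao \cite{Hs10}.

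The starting point of this paper is the work of Hsiao and Marinescu \cite{HM}, where $M$ is relatively compact with smooth boundary. They prove that for each \emph{fixed} $\lambda>0$ the spectral projection of the $\db$-Neumann Laplacian for $[0,\lambda]$ is, near $p$, a complex Fourier integral operator modulo a smooth kernel. They obtain the same conclusion for $\lambda=0$ under a \emph{local closed range} condition, namely
\begin{equation}\label{e-lcr}
\norm{(I-B^{(q)})u}\leq C\norm{\Box^{(q)}u}
\end{equation}
for smooth $u\in\Dom\Box^{(q)}$ supported near $p$. For high powers $L^k$ of a line bundle they had earlier reached the spectral intervals $[0,k^{-N}]$, see \cite{HM14}. We determine how the smooth remainder grows as $\lambda\to0$, and exactly when the expansion survives at $\lambda=0$.

Our setting is the following. We fix a Hermitian metric on $M'$ and a Hermitian holomorphic vector bundle $E$ over $M'$; all forms take values in $E$. We assume that $p$ has a neighbourhood $U$ with $U\cap M=\{\rho<0\}$, where $\rho$ is smooth, $\rho(p)=0$, $d\rho\neq0$, and the Levi form of $U\cap X$ is non-degenerate with $q$ negative eigenvalues. \emph{Nothing is assumed about $M$ outside $U$.} Let $\db$ be the maximal closed extension in $L^2(M)$, let $\db^*$ be its Hilbert space adjoint, and put $\Box=\db\,\db^*+\db^*\db$. We write $B^{(j)}_{\leq\lambda}$ for the spectral projection of $\Box$ on $(0,j)$-forms for the interval $[0,\lambda]$, and $B^{(j)}=B^{(j)}_{\leq0}$.

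Choose a smoothly bounded open set $\hat M\Subset M'$ which is contained in $M$ and agrees with $M$ near $p$. Let
\begin{equation}\label{e-Pi}
\Pi(x,y)=\int_0^\infty e^{it\phi(x,y)}b(x,y,t)\,dt
\end{equation}
be the kernel which \cite[Theorem 1.1]{HM} associates with $\hat M$ near $p$; its properties are recalled in Theorem \ref{t-HM}. The first result shows in particular that, modulo smooth kernels, $\Pi$ does not depend on $\hat M$.

\begin{thm}\label{t-main}
There is a neighbourhood $W$ of $p$ such that $B^{(q)}_{\leq\lambda}-\Pi$ is smooth on $(W\cap\ol M)^2$ for all $0<\lambda\leq1$, and
\begin{equation}\label{e-main}
\big|\partial_x^\alpha\partial_y^\beta\big(B^{(q)}_{\leq\lambda}-\Pi\big)(x,y)\big|
\leq C_{\alpha\beta}\,(1+|\log\lambda|)^{\,n+1+|\alpha|+|\beta|}
\end{equation}
for all multi-indices $\alpha,\beta$. The constants do not depend on $\lambda$ or on $x,y\in W\cap\ol M$.
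\end{thm}

Since $\tr\Pi(x,x)\asymp|\rho(x)|^{-n-1}$, it follows that $\tr B^{(q)}_{\leq\lambda}(x,x)/\tr\Pi(x,x)\to1$ whenever $|\rho(x)|(1+|\log\lambda|)\to0$. This range and the exponent $n+1$ are both best possible.

\begin{thm}\label{t-sharp}
For every $n\geq2$ and $0\leq q\leq n-1$ there are a smoothly bounded $M\Subset M'$ and a point $p$ as above such that, for $x\in M$ near $p$ and $0<\lambda\leq\frac12$,
\[
\tr B^{(q)}_{\leq\lambda}(x,x)\leq C+C\,(\rho(x)\log\lambda)^{-2}\,|\rho(x)|^{-n-1}.
\]
Consequently $\tr(\Pi-B^{(q)}_{\leq\lambda})(x,x)\geq c|\log\lambda|^{n+1}$ if $|\rho(x)\log\lambda|$ equals a suitable large constant and $\lambda$ is small.
\end{thm}

We turn to $\lambda=0$.

\begin{defn}\label{d-log}
We say that $\db$ is \emph{logarithmically stable at $p$} if $p$ has a neighbourhood $V$ with the following property. For every $N\in\N$ there is $C_N$ such that, for all $t\geq1$ and all $(0,q)$-forms $u$ supported in $V$,
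\begin{align}
\dist(u,\Ker\db)&\leq C_N\big(t^{-N}\norm u+e^t\norm{\db u}\big)&&\text{if }u\in\Dom\db,\label{e-log+}\\
\dist(u,\Ker\db^*)&\leq C_N\big(t^{-N}\norm u+e^t\norm{\db^*u}\big)&&\text{if }u\in\Dom\db^*.\label{e-log-}
\end{align}
\end{defn}

Thus \eqref{e-log+} asks that a unit vector with $\norm{\db u}\leq\varepsilon$ lie within $O(|\log\varepsilon|^{-\infty})$ of a closed form. For $q=0$ condition \eqref{e-log-} is empty.

\begin{thm}\label{t-iff}
The kernel $B^{(q)}-\Pi$ is smooth up to the boundary near $(p,p)$ if and only if $\db$ is logarithmically stable at $p$.
\end{thm}

When this is the case we say that \emph{the expansion holds at $p$}. Example \ref{ex-strict} shows that the expansion can hold although \eqref{e-lcr} fails. For $q>0$ the space of harmonic forms depends on the metrics, but the criterion does not.

\begin{cor}\label{c-metric}
Whether the expansion holds at $p$ is unaffected if the metrics on $M'$ and $E$ are replaced by metrics uniformly equivalent to them on $M$. If $M\Subset M'$, it is independent of the metrics.
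\end{cor}

In Euclidean space the criterion becomes geometric. Call $x\in X$ an \emph{extension point} if it has a neighbourhood $V$ such that each holomorphic function on $M$ agrees on $V\cap M$ with a holomorphic function on $V$.

\begin{thm}\label{t-Cn}
Let $M\subset\C^n$ be any domain, with the Euclidean metric and $E=\C$, and let $p$ be a smooth strictly pseudoconvex boundary point. The following are equivalent.
\begin{enumerate}
\item The expansion holds at $p$.
\item The function $B^{(0)}(y,y)$ is unbounded near every boundary point close to $p$.
\item The point $p$ is not a limit of extension points.
\end{enumerate}
\end{thm}

A pseudoconvex domain has no extension points, so this contains the strictly pseudoconvex case of \cite[Theorem 1.3]{HHL}. The envelope of holomorphy was used in \cite{NPTZ}, together with the localization of \cite{DFH}, to prove that the Bergman kernel of a non-pseudoconvex domain blows up. We use the same idea.

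One would most like the expansion to hold, with no further hypothesis, at every strictly pseudoconvex point of a smoothly bounded pseudoconvex domain in a complex manifold. This is false, even for the leading term and under strong additional assumptions.

\begin{thm}\label{t-counter}
For every $n\geq3$ there are a projective manifold $M'$ of dimension $n$ and a Stein domain $M\subset M'$, whose boundary is real analytic, pseudoconvex, and strictly pseudoconvex on a dense open set, with the following properties.
\begin{enumerate}
\item For $E=\C$ and any metrics, the expansion fails at every strictly pseudoconvex point $p$. For suitable metrics,
$\limsup_{x\to p}B^{(0)}(x,x)/\Pi(x,x)\leq\frac12$ at all such points.
\item There is a holomorphic line bundle $E$ on $M'$ for which $B^{(0)}=0$.
\end{enumerate}
\end{thm}

We do not know whether such an example exists for $n=2$. Nor do we know whether logarithmic stability is strictly weaker than \eqref{e-lcr} when $M$ is relatively compact with smooth boundary.

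Section \ref{s-prelim} fixes the notation and recalls the results we quote. Section \ref{s-loc} localizes the spectral kernel for $\lambda=1$. The main step is in Section \ref{s-quasi}, where the reproducing vectors of that kernel are approximated by forms which are closed, or co-closed, up to exponentially small errors. Theorems \ref{t-main} and \ref{t-iff} are proved in Section \ref{s-proof}. Section \ref{s-ex} contains the examples and the proof of Theorem \ref{t-Cn}.

\section{Preliminaries}\label{s-prelim}

\subsection{Notations}
We write $(\,\cdot\,|\,\cdot\,)$ and $\norm\cdot$ for the inner product and norm of $L^2(M)$, and $\norm\cdot_{m,V}$ for the norm of $H^m(V\cap M)$. The form degree is omitted when it is clear. We put $Q(u)=\norm{\db u}^2+\norm{\db^*u}^2$ on $\Dom Q=\Dom\db\cap\Dom\db^*$. The positive constants $C,c$ may change from line to line.

Let $P_+$ and $P_-$ be the orthogonal projections onto $(\Ker\db)^\perp$ and $(\Ker\db^*)^\perp$. Then $I=B+P_++P_-$, and the left sides of \eqref{e-log+} and \eqref{e-log-} are $\norm{P_\pm u}$. The spectral projections commute with $\db$, $\db^*$ and $P_\pm$. Since $Q(P_+u)=\norm{\db u}^2$ and $Q(P_-u)=\norm{\db^*u}^2$, we have
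\begin{equation}\label{e-spec}
\norm{(I-B_{\leq\lambda})P_+u}\leq\lambda^{-1/2}\norm{\db u},\qquad
\norm{(I-B_{\leq\lambda})P_-u}\leq\lambda^{-1/2}\norm{\db^*u}
\end{equation}
for $u\in\Dom\db$ and $u\in\Dom\db^*$ respectively.

Let $\sharp$ be the conjugate linear Hodge isometry from $E$-valued $(0,q)$-forms to $E^*$-valued $(n,n-q)$-forms, so that $(u|v)=\int_Mu\wedge\sharp v$. We always extend $\sharp v$ by zero outside $M$. We use the following standard consequence of Friedrichs' lemma (see \cite{Ho65,CS01}). A form $v$ with compact support in $U$ belongs to $\Dom\db^*$ if and only if $\db\sharp v\in L^2(U)$, and then $\norm{\db^*v}=\norm{\db\sharp v}$. In particular, membership in $\Dom Q$ is a local condition for such forms.

We fix holomorphic coordinates centred at $p$ and a holomorphic frame of $E$, and write $\Bb_r$ for the coordinate ball of radius $r$. After a dilation, $\Bb_6$ lies in any prescribed neighbourhood of $p$. We use this freedom without further comment.

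\subsection{Local regularity}
Condition $Z(j)$ means that the Levi form has at least $n-j$ positive or at least $j+1$ negative eigenvalues. If it holds on the whole boundary of a smoothly bounded relatively compact open set, then the ranges of $\db$ in degrees $j$ and $j+1$ are closed \cite{Ho65,FK72}.

On $U\cap X$, condition $Z(j)$ holds for every $j\neq q$. For such $j$, open sets $V\Subset V'\Subset U$ and $a\in\Dom\Box^{(j)}$, Kohn's local regularity theorem \cite{KN65,FK72,Ko79} gives
\begin{equation}\label{e-kohn}
\norm a_{m+1,V}\leq C\big(\norm{\Box a}_{m,V'}+\norm{\Box a}+\norm a\big),
\end{equation}
the left side being finite when the right side is. This is a local statement. It uses only the identity $Q(a,\psi)=(\Box a|\psi)$ for $\psi$ supported in $V'$, so it holds for $M$ as well as for $\hat M$. (One may also test against the properly supported parametrix of \cite[Section 4]{HM}.)

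\begin{lem}\label{l-reg}
Let $V\Subset V'\Subset U$ and $m\in\N$.
\begin{enumerate}
\item If $j\neq q$ and $a\in\Ran B^{(j)}_{\leq1}$, then $\norm a_{m,V}\leq C\norm a$.
\item If $u\in\Dom Q$ has degree $q$, then
\[
\norm{(I-B_{\leq1})u}_{m,V}\leq C\big(\norm{\db u}_{m,V'}+\norm{\db^*u}_{m,V'}+Q(u)^{1/2}\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), iterate \eqref{e-kohn} and use $\norm{\Box^ka}\leq\norm a$. For (2), let $G=\Box^{-1}(I-B_{\leq1})$, an operator of norm at most $1$. Then $(I-B_{\leq1})u=\db^*G\db u+\db G\db^*u$. The form $G\db u$ has degree $q+1$ and satisfies $\Box G\db u=\db u-B_{\leq1}\db u$, so it is estimated by \eqref{e-kohn} and (1). The same applies to $G\db^*u$.
\end{proof}

\subsection{The model kernel}
Let $\hat B$ be the spectral projection for $[0,1]$ on $(0,q)$-forms on $\hat M$.

\begin{thm}[{\cite[Theorem 1.1, Corollary 1.2, Remark 1.5]{HM}}]\label{t-HM}
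Near $(p,p)$, modulo kernels smooth up to the boundary,
\[
\hat B\equiv\Pi\equiv F(-i\phi)^{-n-1}+G\log(-i\phi).
\]
Here $\Pi$ is as in \eqref{e-Pi} with a symbol $b\in S^n_{1,0}$, the functions $F,G,\phi$ are smooth up to the boundary, and $F(p,p)\neq0$. The phase satisfies $\operatorname{Im}\phi\geq0$ and $\phi(x,y)=-\ol{\phi(y,x)}$. It vanishes exactly on the diagonal of $X$, and there $d_x\phi=-\omega_0-i\,d\rho$, where $\omega_0$ is a real form whose restriction to $X$ does not vanish, and $\rho$ is normalized by $|d\rho|=1$ on $X$.
\end{thm}

The function $\operatorname{Im}\phi$ is non-negative and increases along the inward normal in each variable. We may therefore assume that on $(\Bb_6\cap M)^2$
\begin{equation}\label{e-phase}
\operatorname{Im}\phi(y,x)\geq c(|\rho(x)|+|\rho(y)|),\qquad|\hat B(y,x)|\asymp|\phi(y,x)|^{-n-1}.
\end{equation}
We may also assume that $T_y\phi(y,x)\neq0$ for a real vector field $T$ tangent to $X$.

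\section{Localization of the spectral kernel}\label{s-loc}

Let $W=\Bb_{1/4}$, and fix a real $\zeta\in\mathscr C^\infty_0(\Bb_1)$ equal to $1$ on $\Bb_{1/2}$. Write $(0,q)$-forms as $f=\sum f_ae_a$ in a smooth orthonormal frame. We consider the functionals
\[
\ell(f)=\partial^\alpha f_a(x),\qquad x\in W\cap M,\qquad\text{and we put}\quad\mu=\frac{n+1}2+|\alpha|>1.
\]
In this section and the next, constants may depend on $\alpha$ but \emph{never on $x$}.

By interior ellipticity there is a unique $v_\ell\in\Ran B^{(q)}_{\leq1}$ with $(f|v_\ell)=\ell(B_{\leq1}f)$ for all $f\in L^2$. Let $P\leq B_{\leq1}$ be an orthogonal projection, and let $\ell'$ be a second functional, given by $y,\beta,a'$. Then the entries of the kernel of $P$ satisfy
\begin{equation}\label{e-gram}
\partial_x^\alpha\partial_y^\beta P_{aa'}(x,y)=(Pv_{\ell'}|Pv_\ell).
\end{equation}
Let $\hat v_\ell=\partial_x^\alpha(\hat B(\cdot,x)e_a(x))$ be the corresponding vector for $\hat M$. We regard $u_\ell=\zeta\hat v_\ell$ as a form on $M$.

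\begin{lem}\label{l-loc}
We have $Q(u_\ell)\leq C$ and $\norm{v_\ell-u_\ell}\leq C$. The kernel $B^{(q)}_{\leq1}-\Pi$ is smooth on $(W\cap\ol M)^2$, with bounded derivatives.
\end{lem}

\begin{proof}
On $\hat M$, the form $a=\db\hat v_\ell$ lies in the spectral space of degree $q+1$ for $[0,1]$. Lemma \ref{l-reg}(1) and Sobolev's inequality give $\norm a^2=\ell(\db^*a)\leq C\norm a$. So $a$ is bounded in $L^2$, and hence in every $H^m(\Bb_1\cap M)$. The same holds for $\db^*\hat v_\ell$. By Theorem \ref{t-HM}, $\hat v_\ell$ is bounded on $\supp d\zeta$. Hence $Q(u_\ell)\leq C$, and likewise $Q(\zeta u_\ell)\leq C$.

Let $f\in\Ran B^{(q)}_{\leq1}$. By Lemma \ref{l-reg}(1), the forms $\db f$ and $\db^*f$ are $O(\norm f)$ in every $H^m(\Bb_1\cap M)$. Applying Lemma \ref{l-reg}(2) on $\hat M$ to $\zeta f$, we get
\[
(f|u_\ell)=\ell(\hat B\zeta f)=\ell(f)+O(\norm f).
\]
Thus $\norm{B_{\leq1}u_\ell-v_\ell}\leq C$. Also $\norm{(I-B_{\leq1})u_\ell}^2\leq Q(u_\ell)$, so $\norm{v_\ell-u_\ell}\leq C$.

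Put $\kappa=(\hat v_\ell|\hat v_{\ell'})_{\hat M}=\ell'(\hat v_\ell)$. Lemma \ref{l-reg}(2), applied on $M$ to $u_\ell$ and on $\hat M$ to $\zeta u_\ell$, gives
\begin{equation}\label{e-kappa}
(u_\ell|v_{\ell'})=\ell'(B_{\leq1}u_\ell)=\kappa+O(1),\qquad
(u_\ell|u_{\ell'})=\ell'(\hat B\zeta u_\ell)=\kappa+O(1).
\end{equation}
By symmetry $(v_\ell|u_{\ell'})=\kappa+O(1)$. Expanding $(v_\ell-u_\ell|v_{\ell'}-u_{\ell'})=O(1)$, we obtain $(v_\ell|v_{\ell'})=\kappa+O(1)$. By \eqref{e-gram}, all derivatives of $B_{\leq1}-\hat B$ are bounded on $(W\cap M)^2$.
\end{proof}

We also need two size estimates. Let $\mathcal K$ be the Bochner--Martinelli--Koppelman operator on $\C^n$. It is convolution with a kernel which is homogeneous of degree $1-2n$ and smooth off the origin. It maps $H^{-1}_{\rm comp}$ to $L^2_{\rm loc}$, and $\beta=\db\mathcal K\beta+\mathcal K\db\beta$ for compactly supported $\beta$.

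\begin{lem}\label{l-size}
For $0<t\leq1$, let $\Sigma_t=\{z\in\Bb_4:\ |\rho(z)|>t\text{ or }z\notin\Bb_1\}$. Then
\[
\norm{u_\ell}_{L^2(\rho<-t)}\leq Ct^{-\mu},\qquad
\norm{\mathcal K\sharp u_\ell}_{L^2(\Sigma_t)}\leq Ct^{1-\mu}.
\]
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{e-vol}
\operatorname{vol}\{y\in\Bb_1\cap M:\ |\phi(y,x)|\leq r\}\leq Cr^{n+1}.
\end{equation}
We may take $r$ small. Choose $x'$ with $\rho(x')=\rho(x)-r$ and $|x'-x|\leq Cr$. On the set in \eqref{e-vol} we have $|\phi(y,x')|\leq Cr$, so $|\hat B(y,x')|\geq cr^{-n-1}$ by \eqref{e-phase}. On the other hand, $\int|\hat B(y,x')|^2dy=\tr\hat B(x',x')\leq Cr^{-n-1}$. This proves the claim.

Up to a uniformly smooth term, $u_\ell(y)=\zeta(y)\int_0^\infty e^{is\phi(y,x)}a(y,x,s)\,ds$ with $a$ a symbol of order $n+|\alpha|$. A dyadic partition of unity in $s$ gives $u_\ell=\sum_{j\geq0}u_j$, where $u_0$ is uniformly smooth and $s\asymp2^j$ in $u_j$ for $j\geq1$. Integration by parts in $s$ shows that for every $L$
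\[
|u_j(y)|\leq C_L2^{j(n+1+|\alpha|)}(1+2^j|\phi(y,x)|)^{-L}.
\]
Together with \eqref{e-vol} and \eqref{e-phase}, this yields, for every integer $N\geq0$,
\begin{equation}\label{e-dy1}
\norm{u_j}\leq C2^{j\mu},\qquad\norm{u_j}_{L^2(\rho<-t)}\leq C_N2^{j\mu}(2^jt)^{-N}.
\end{equation}
Summing over $j$ gives the first assertion.

Now pair $u_j$ with a test form, and integrate by parts $N$ times using $(isT_y\phi)^{-1}T_y$. There are no boundary terms, because $T$ is tangent to $X$. The order of the symbol drops by $N$, and at most $N$ derivatives fall on the test form. Hence $\beta_j=\sharp u_j$ satisfies
\begin{equation}\label{e-dy2}
\norm{\beta_j}_{H^{-N}(\C^n)}\leq C_N2^{j(\mu-N)}.
\end{equation}
Taking $N=1$ and using $\mu>1$, we see that the terms with $2^jt\leq1$ contribute at most $Ct^{1-\mu}$ to $\norm{\mathcal K\sharp u_\ell}_{L^2(\Bb_4)}$.

For the other terms, cut off the kernel smoothly at scale $t$ and write $\mathcal K=\mathcal K'+\mathcal K''$. The kernel of $\mathcal K'$ is supported in $\{|z|\leq c_0t\}$ and has $L^1$ norm $O(t)$. For $N\geq2$, the derivatives of order at most $N$ of the kernel of $\mathcal K''$ are $O(t^{1-N})$ in $L^1(\Bb_6)$. If $c_0$ is small, the restriction of $\mathcal K'\beta_j$ to $\Sigma_t$ involves only the values of $\beta_j$ on $\{\rho<-t/2\}$. By \eqref{e-dy1} and \eqref{e-dy2},
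\[
\norm{\mathcal K\beta_j}_{L^2(\Sigma_t)}\leq Ct\norm{\beta_j}_{L^2(\rho<-t/2)}+Ct^{1-N}\norm{\beta_j}_{H^{-N}}\leq Ct\,2^{j\mu}(2^jt)^{-N}.
\]
For $N>\mu$, the sum over $2^jt>1$ is $O(t^{1-\mu})$.
\end{proof}

\section{Exponentially accurate approximate solutions}\label{s-quasi}

\subsection{An approximation lemma}
Fix a constant Hermitian metric on $\C^n$. We call a function \emph{$k$-positive} if at each point the sum of the $k$ smallest eigenvalues of its complex Hessian is positive. This condition is open, and it is preserved by adding plurisubharmonic functions.

The next lemma is a quantitative form of the approximation theorem of Andreotti and Grauert \cite{AG62}. The use of the normal part of the Hessian in its proof goes back to Donnelly and Fefferman \cite{DF83}.

\begin{lem}\label{l-runge}
Let $\varphi\in\mathscr C^\infty(\ol\Bb_4)$ be $(k+1)$-positive, where $0\leq k\leq n-1$. Let $g$ be a $\db$-closed $L^2$ form of type $(0,k)$ on $\Bb_4\cap\{\varphi<0\}$. For $K\geq1$ put $A=\norm g_{L^2(\varphi<-1/K)}$. Then there is a $\db$-closed $L^2$ form $g_K$ on $\Bb_4$ such that
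\[
\norm{g_K}_{L^2(\varphi\leq2/K)}\leq CA,\qquad
\norm{g-g_K}_{L^2(\varphi\leq-\delta)}\leq Ce^{-\delta K/2}A\quad\text{for }\delta\geq2/K.
\]
The constant does not depend on $g$, $K$ or $\delta$.
\end{lem}

\begin{proof}
Let $\Lambda(s)=s+\log(1+e^s)$, so that $\Lambda'>0$ and $\Lambda''>0$. We work in $L^2(\Bb_4,e^{-\Phi})$ with $\Phi=\Lambda(K\varphi)$. We have
\[
i\partial\db\Phi=K\Lambda'(K\varphi)\,i\partial\db\varphi+K^2\Lambda''(K\varphi)\,i\partial\varphi\wedge\db\varphi.
\]
The first term acts non-negatively on $(0,k+1)$-forms. Since the ball is pseudoconvex, the Morrey--Kohn--H\"ormander inequality \cite{Ho65} gives
\begin{equation}\label{e-MKH}
K^2\int\Lambda''(K\varphi)\,|(\db\varphi)^{\wedge,*}h|^2e^{-\Phi}\leq\norm{\db h}^2_\Phi+\norm{\db^*_\Phi h}^2_\Phi
\end{equation}
for $(0,k+1)$-forms $h\in\Dom\db\cap\Dom\db^*_\Phi$. Here $(\db\varphi)^{\wedge,*}$ is the adjoint of exterior multiplication by $\db\varphi$.

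Let $\eta$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. The form
\[
\vartheta=\db(\eta(K\varphi)g)=K\eta'(K\varphi)\,\db\varphi\wedge g
\]
is closed on $\Bb_4$. On its support, $\Lambda''(K\varphi)$ and $e^{-\Phi}$ are bounded above and below independently of $K$. So \eqref{e-MKH} gives $|(\vartheta|h)_\Phi|\leq CA\norm{\db^*_\Phi h}_\Phi$ for closed $h\in\Dom\db^*_\Phi$. Projecting onto $\Ker\db$ extends this to all $h\in\Dom\db^*_\Phi$. By duality there is $w$ with $\db w=\vartheta$ and $\norm w_\Phi\leq CA$.

Put $g_K=\eta(K\varphi)g-w$. Where $\varphi\leq2/K$ we have $e^{-\Phi}\geq c$. Where $\varphi\leq-\delta$ we have $e^{-\Phi}\geq\frac12e^{\delta K}$ and $g-g_K=w$. Both estimates follow.
\end{proof}

The lemma applies componentwise to $(n,k)$-forms and to forms with values in a trivial bundle.

\subsection{Two auxiliary domains}
Put $q_+=q$, $q_-=n-1-q$ and $\rho_\pm=e^{\pm a\rho}-1$. For large $a$, the complex Hessian of $\rho_\pm$ at $p$ has $n-q_\pm$ positive eigenvalues. For each sign, choose a constant metric in which the remaining $q_\pm$ eigenvalues are small. After a dilation, $\rho_\pm$ is $(q_\pm+1)$-positive on $\ol\Bb_5$.

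Let $\tau\geq0$ be smooth and vanish exactly on $\ol\Bb_1$. For small $\varepsilon>0$ the functions
\[
\varphi_\pm=\rho_\pm-\varepsilon\tau
\]
are still $(q_\pm+1)$-positive. Let $\varkappa\geq0$ be a smooth convex function which vanishes on $\Bb_4$ and is so large near $\partial\Bb_5$ that $\varphi_\pm+\varkappa>0$ there, for all small $\varepsilon$. By Sard's theorem we may take $\varepsilon$ to be a regular value of $(\rho_\pm+\varkappa)/\tau$ on $\{\tau>0\}$. Then
\[
D_\pm=\{z\in\Bb_5:\ \varphi_\pm+\varkappa<0\}
\]
are smoothly bounded, and their Levi forms have everywhere at least $n-1-q_\pm$ positive eigenvalues.

Therefore $D_+$ satisfies $Z(q+1)$, and for $q\geq1$ the open set $\Omega_-=\mathbb{CP}^n\setminus\ol D_-$ satisfies $Z(q-1)$. So on $(0,q)$-forms, $\db$ has closed range on $D_+$ and $\db^*$ has closed range on $\Omega_-$. Both $D_+$ and $\Omega_-$ agree with $M$ in $\Bb_1$.

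Finally, fix $\chi\in\mathscr C_0^\infty(\Bb_3)$ equal to $1$ on $\Bb_2$, and fix $\delta>0$ with $\varepsilon\tau\geq2\delta$ on $\supp d\chi$.

\subsection{The construction}

\begin{thm}\label{t-quasi}
There are $K_0,c>0$ with the following property. For every $\ell$ and every $K\geq K_0$ there are $(0,q)$-forms $u_K^+\in\Dom\db$ and $u_K^-\in\Dom\db^*$, supported in $\Bb_3$, such that
\[
\norm{v_\ell-u_K^\pm}\leq CK^\mu,\qquad\norm{\db u_K^+}+\norm{\db^*u_K^-}\leq Ce^{-cK}.
\]
\end{thm}

\begin{proof}
By Lemma \ref{l-loc} we may replace $v_\ell$ by $u_\ell$. We take $K_0=\max(1,2/\delta)$.

\emph{Construction of $u_K^+$.} Extend $u_\ell$ by zero to $D_+$. Since $\norm{\db u_\ell}\leq C$ and $\db$ has closed range, there is $w_+$ with $\norm{w_+}_{L^2(D_+)}\leq C$ such that $g=u_\ell-w_+$ is closed on $D_+$. By Lemma \ref{l-size},
\[
\norm g_{L^2(\Bb_4\cap\{\varphi_+<-1/K\})}\leq CK^\mu.
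\]
Apply Lemma \ref{l-runge} to $g$ and $\varphi_+$. Since $M\cap\Bb_4\subset\{\varphi_+<0\}$, we may define $u_K^+=\chi(g-g_K)$ on $M$. Then $u_\ell-u_K^+=\chi(w_++g_K)$ has norm $O(K^\mu)$. On $M\cap\supp d\chi$ we have $\varphi_+\leq-2\delta$. Hence $\db u_K^+=\db\chi\wedge(g-g_K)$ has norm $O(K^\mu e^{-\delta K})$.

\emph{Construction of $u_K^-$.} If $q=0$, take $u_K^-=u_\ell$. Let $q\geq1$ and put $\beta_0=\sharp u_\ell$, so that $\norm{\db\beta_0}\leq C$. Use the closed range of $\db^*$ on $\Omega_-$ and the Hodge operator of $\mathbb{CP}^n$. We obtain a form $w_-$ supported in $\ol\Omega_-$, with $L^2$ norm $O(1)$, such that $\beta=\beta_0-w_-$ is $\db$-closed on $\mathbb{CP}^n$.

The form $\beta-\db\mathcal K\beta_0=\mathcal K\db\beta_0-w_-$ is closed and is $O(1)$ in $L^2(\Bb_4)$. Its type is $(n,n-q)$ with $n-q\geq1$, so it equals $\db\gamma_1$ with $\norm{\gamma_1}_{L^2(\Bb_4)}\leq C$. Put $\gamma=\mathcal K\beta_0+\gamma_1$. Then $\db\gamma=\beta$, and $\gamma$ is a closed form of type $(n,q_-)$ on $\Bb_4\cap\{\varphi_-<0\}$.

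In $\Bb_4$, the sets $\{\varphi_-<-1/K\}$ and $\{\rho_-\geq1/K\}$ are contained in $\Sigma_{c/K}$. By Lemma \ref{l-size}, the $L^2$ norm of $\gamma$ on each of them is $O(K^{\mu-1})$. Let $\gamma_K$ be given by Lemma \ref{l-runge} for $\gamma$ and $\varphi_-$.

Let $\theta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\theta_K=\theta(K\rho_-)$. Consider the closed form
\[
\sigma=\db\big(\theta_K(\gamma-\gamma_K)\big)=\theta_K\beta+\db\theta_K\wedge(\gamma-\gamma_K)
\]
on $\Bb_4$. Both terms on the right are supported in $\{\rho_-\geq0\}=\ol M\cap\Bb_4$. We can therefore define $u_K^-\in\Dom\db^*$ by $\sharp u_K^-=\chi\sigma$. Then
\[
\beta_0-\chi\sigma=\chi\big((1-\theta_K)\beta_0+\theta_Kw_--\db\theta_K\wedge(\gamma-\gamma_K)\big).
\]
The first term is $O(K^\mu)$ by Lemma \ref{l-size}, and the second is $O(1)$. On $\supp d\theta_K$ we have $\rho_-\geq1/K$ and $\varphi_-\leq2/K$. So $\gamma$ and $\gamma_K$ are $O(K^{\mu-1})$ there, and the third term is $O(K^\mu)$.

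Finally, on $\supp d\chi\cap\supp\theta_K$ we have $\varphi_-\leq2/K-2\delta\leq-\delta$. There $\beta=0$, and $\gamma-\gamma_K$ has norm $O(K^{\mu-1}e^{-\delta K/2})$. Hence
\[
\norm{\db^*u_K^-}=\norm{\db\chi\wedge\sigma}\leq CK^\mu e^{-\delta K/2}.
\]
The theorem follows with $c=\delta/4$.
\end{proof}

\section{Proofs of Theorems \ref{t-main} and \ref{t-iff}}\label{s-proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $R_\lambda=B_{\leq1}-B_{\leq\lambda}$. Since $R_\lambda B=0$, Theorem \ref{t-quasi} and \eqref{e-spec} give
\[
\norm{R_\lambda v_\ell}\leq\sum_\pm\big(\norm{v_\ell-u_K^\pm}+\norm{R_\lambda P_\pm u_K^\pm}\big)\leq CK^\mu+C\lambda^{-1/2}e^{-cK}.
\]
Choosing $K=K_0+|\log\lambda|/2c$, we get $\norm{R_\lambda v_\ell}\leq C(1+|\log\lambda|)^\mu$. By \eqref{e-gram} and the Cauchy--Schwarz inequality, the kernel of $R_\lambda$ satisfies the bound \eqref{e-main}. Lemma \ref{l-loc} completes the proof.
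\end{proof}

Put $R=B^{(q)}_{\leq1}-B^{(q)}$. By Lemma \ref{l-loc}, the expansion holds at $p$ if and only if the kernel of $R$ is smooth up to the boundary near $(p,p)$.

\begin{proof}[Proof of Theorem \ref{t-iff}: sufficiency]
Arrange that $\Bb_6\subset V$, and fix $N>\mu$. Apply \eqref{e-log+} and \eqref{e-log-} with $t=\max(1,cK/2)$, where $c$ is as in Theorem \ref{t-quasi}. We obtain
\[
\norm{P_\pm(u_K^\pm-u_{2K}^\pm)}\leq C\big(K^{\mu-N}+e^{-cK/2}\big).
\]
The same inequalities show that $P_\pm u_K^\pm\to0$ as $K\to\infty$ for fixed $\ell$, because $\norm{u_K^\pm}\leq\norm{v_\ell}+CK^\mu$. Summing over $K=2^jK_0$ gives $\norm{P_\pm u^\pm_{K_0}}\leq C$, and hence $\norm{P_\pm v_\ell}\leq C$. Thus $Rv_\ell=P_+v_\ell+P_-v_\ell$ is bounded uniformly in $x$. By \eqref{e-gram}, all derivatives of the kernel of $R$ are bounded on $(W\cap M)^2$.
\end{proof}

The converse rests on a logarithmic continuation estimate in one variable, of the kind familiar from the work of John \cite{Jo60}. Let
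\[
S=\{s\in\C:\ |\arg s|\leq\pi/4,\ |s|\leq1/2\},\qquad S'=\{s\in\C:\ |s-1/4|\leq1/100\}.
\]

\begin{lem}\label{l-one}
Let $N\geq1$ and $\norm\Phi_{\mathscr C^N(S)}\leq A$. Suppose that $|\partial\Phi/\partial\ol s|\leq a$ on $S$ and $|\Phi|\leq a$ on $S'$. Then $|\Phi(0)|\leq C_N(t^{-N/4}A+e^ta)$ for all $t\geq1$.
\end{lem}

\begin{proof}
We may assume that $a\leq Ae^{-t}$, since otherwise the claim is trivial. Subtracting the Cauchy transform of $1_S\,\partial\Phi/\partial\ol s$ changes $\Phi$ by $O(a)$. It produces a holomorphic function which is $O(A)$ on $S$ and $O(Ae^{-t})$ on $S'$.

At a real point $s\in(0,\frac18]$, the harmonic measure of $\partial S'$ in $S\setminus S'$ is at least $cs^2$, by comparison with $\operatorname{Re}s^2$. The two constants theorem gives $|\Phi(s)|\leq CAe^{-cts^2}$ for such $s$. By Taylor's formula,
\[
\Phi(0)=\sum_{k=1}^N(-1)^{k+1}\binom Nk\Phi(kh)+O(Ah^N).
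\]
It remains to take $h=t^{-1/4}/(8N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-iff}: necessity]
Suppose that the kernel of $R$ is smooth near $(p,p)$. After a linear change of coordinates and a rescaling of $\rho$, we may assume that $|d\rho-d\operatorname{Re}z_n|\leq\frac1{10}$ on $\Bb_1$. By \eqref{e-gram} we may also assume that
\begin{equation}\label{e-smooth}
\norm f_{\mathscr C^m(\Bb_1\cap\ol M)}\leq C_m\norm f\qquad\text{for all }f\in\Ran R\text{ and }m\in\N.
\end{equation}
Let $V=\Bb_{1/100}$ and $\mathbf e=(0,\dots,0,1)$. For $z\in V$ and $s\in S$ we have
\begin{equation}\label{e-mono}
\rho(z-s\mathbf e)\leq\rho(z)\leq\rho(z+s\mathbf e).
\end{equation}
If $s\in S'$, then $z+s\mathbf e\notin\ol M$, and $z-s\mathbf e$ lies in the ball $\Bb'\Subset M$ of centre $-\mathbf e/4$ and radius $\frac1{10}$. We translate forms coefficientwise, using the holomorphic frames. If $\iota$ denotes contraction with $\partial/\partial\ol z_n$, then $\partial/\partial\ol z_n=\db\iota+\iota\db$.

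Let $u$ be supported in $V$. By \eqref{e-spec} with $\lambda=1$, it suffices to estimate $\norm{RP_\pm u}$. So it is enough to estimate $(u|f)$ for unit vectors $f\in\Ran RP_\pm$.

\emph{Proof of \eqref{e-log-}.} Here $q\geq1$, $u\in\Dom\db^*$ and $\db f=0$. Put
\[
\Phi(s)=\int_Mf(z-s\mathbf e)\wedge\sharp u(z),\qquad s\in S,
\]
so that $\Phi(0)=(f|u)$. By \eqref{e-smooth} and \eqref{e-mono}, $\norm\Phi_{\mathscr C^N}\leq C_N\norm u$. Since $\partial f/\partial\ol z_n=\db\iota f$, integration by parts gives $|\partial\Phi/\partial\ol s|\leq C\norm{\db^*u}$. On $\Bb'$ we have $f=\db h$ with $h=O(1)$ in $L^2$, so $|\Phi|\leq C\norm{\db^*u}$ on $S'$. Lemma \ref{l-one}, with $4N$ in place of $N$, proves \eqref{e-log-}.

\emph{Proof of \eqref{e-log+}.} Here $u\in\Dom\db$ and $\db^*f=0$. Thus $\beta=\sharp f$ is smooth on $\Bb_1\cap\ol M$, and its extension by zero is closed. We first flatten $\beta$ along $X$, as in \cite{AH72}.

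Suppose that a smooth form $\rho^jb$ on $\Bb_1\cap\ol M$ has a closed extension by zero. Then $\db\rho\wedge b=0$ on $X$. This follows from the absence of a jump term if $j=0$, and from $\db(\rho^jb)=0$ if $j\geq1$. Putting $b'=|\db\rho|^{-2}(\db\rho)^{\wedge,*}b$, we get
\[
\rho^jb-\db\big(\rho^{j+1}b'/(j+1)\big)=O(\rho^{j+1}).
\]
By induction, $\beta=\beta'+\db(\rho\beta'')$ with $\beta'=O(\rho^{N+1})$. By \eqref{e-smooth}, the derivatives of $\beta'$ and $\beta''$ are bounded independently of $f$. The extension of $\beta'$ by zero is closed and of class $\mathscr C^N$. Put
\[
\Phi(s)=\int_Mu(z)\wedge\beta'(z+s\mathbf e),\qquad s\in S.
\]
Then $(u|f)=\Phi(0)+O(\norm{\db u})$ and $\norm\Phi_{\mathscr C^N}\leq C_N\norm u$. Also $\Phi=0$ on $S'$. By \eqref{e-mono}, the form $\iota\beta'(z+s\mathbf e)$ vanishes for $z\in V\setminus\ol M$. We may therefore integrate by parts, which gives $|\partial\Phi/\partial\ol s|\leq C_N\norm{\db u}$. Since $N$ is arbitrary, Lemma \ref{l-one} proves \eqref{e-log+}.
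\end{proof}

\begin{proof}[Proof of Corollary \ref{c-metric}]
Estimate \eqref{e-log+} is invariant under passage to equivalent norms. The operator $\sharp$ identifies $\db^*$, up to sign, with the transpose of $\db$ for the pairing $\int_Mu\wedge\beta$. This pairing does not involve the metrics, so \eqref{e-log-} is invariant as well.
\end{proof}

\section{Applications and examples}\label{s-ex}

\subsection{Domains in $\C^n$}

\begin{proof}[Proof of Theorem \ref{t-Cn}]
Clearly (1) implies (2). Near an extension point every $L^2$ holomorphic function is bounded, so $B^{(0)}(y,y)$ is bounded there by the uniform boundedness principle. Hence (2) implies (3).

Assume (3), and let $V_0$ be a small ball about $p$ containing no extension point. Let $\pi:\tilde M\to\C^n$ be the envelope of holomorphy of $M$. It is a Stein Riemann domain containing $M$, see \cite[Section 5.4]{Ho90}.

We claim that $L\cap M$ is closed in $\tilde M$ for every compact $L\subset V_0$. Otherwise a sequence in $L\cap M$ converges to a point $\tilde x\in\tilde M\setminus M$, and $x=\pi(\tilde x)\in L\cap X$. Take a small ball $V_1$ about $x$ such that $V_1\cap M$ is connected and $\pi$ has an inverse on $V_1$ sending $x$ to $\tilde x$. This inverse agrees with the inclusion $M\subset\tilde M$ at some point of $V_1\cap M$, hence on all of $V_1\cap M$. Then $x$ is an extension point, a contradiction.

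For small $\varepsilon$, the function $\psi_0=\rho_+-\varepsilon|z-p|^2$ is strictly plurisubharmonic on $V_0$. For small $\delta$, a regularized maximum of $\psi_0$ and $-\delta$ on $V_0\cap M$ is constant outside a compact subset of $V_0$. By the claim, it extends as a constant to a bounded smooth plurisubharmonic function $\psi$ on $\tilde M$. It equals $\psi_0$ on $V\cap M$ for some neighbourhood $V$ of $p$.

Let $u\in\Dom\db$ be supported in $V$. By the claim, $\db u$ extends by zero to a closed form on $\tilde M$. H\"ormander's estimate with weight $\psi$, in the form \cite[Th\'eor\`eme 4.1]{De82}, gives $w$ with $\db w=\db u$ and $\norm w\leq C\norm{\db u}$. Hence $\dist(u,\Ker\db)\leq C\norm{\db u}$, and (1) follows from Theorem \ref{t-iff}.
\end{proof}

\begin{rem}
The last two paragraphs also apply with $\tilde M=M$ in the following situation: $M\subset M'$ carries a complete K\"ahler metric, and $E\otimes K_{M'}^{-1}$ is Nakano semipositive on $M$. The expansion then holds at every smooth strictly pseudoconvex point. In particular it holds for $E=K_{M'}$ on the domain of Theorem \ref{t-counter}.
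\end{rem}

\begin{ex}\label{ex-strict}
Remove from the unit ball of $\C^n$ a round sphere of real dimension $2n-2$ contained in $\{|z|<\frac12\}$, and let $M$ be the connected double cover of what remains. It has two sheets over the shell $\{\frac12<|z|<1\}$. Form $M'$ by continuing the first sheet across the unit sphere, and let $p=(1,0,\dots,0)$ on that sheet. Use the flat metric, and give $E=\C$ the weight $1$ except on the second sheet over the shell. There use a positive radial weight $h$, equal to $1$ near $|z|=\frac12$ and vanishing to infinite order at $|z|=1$.

By Hartogs' theorem, all holomorphic functions on $M$ are pulled back from the ball. So $B^{(0)}$ is the Bergman kernel of the ball with weight $1+h$, where $h=1$ for $|z|\leq\frac12$. This weight changes the norms of monomials of degree $k$ by a factor $1+O(k^{-\infty})$. The kernel therefore differs from that of the ball by a smooth function, and the expansion holds at $p$.

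Now let $u_k=\chi z_1^k$ on the first sheet, where $\chi$ is a cut-off function equal to $1$ near $p$ and satisfying the $\db$-Neumann boundary condition. Then $\norm{\Box u_k}\leq Ce^{-ck}$, whereas
\[
\norm{(I-B^{(0)})u_k}^2\geq\tfrac12\int|u_k|^2h\geq e^{-o(k)}.
\]
So \eqref{e-lcr} fails in every neighbourhood of $p$.
\end{ex}

\subsection{Optimality of the logarithmic bound}

\begin{proof}[Proof of Theorem \ref{t-sharp}]
Let $\omega\Subset\R^n$ be a smooth domain whose closure is diffeomorphic to a closed ball. We require a boundary point $s_0$ which lies in the interior of the convex hull of $\omega$, and at which the second fundamental form is non-degenerate with $q$ negative eigenvalues. Such a point can be placed at the bottom of a dent in a ball. Let $M'=\C^n/(2\pi i\mathbb Z)^n$ with the flat metric and coordinates $z=s+i\theta$. Put $M=\{s\in\omega\}$, $E=\C$ and $p=s_0$. The Levi form at $p$ has the required signature.

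Decompose forms into Fourier modes $e^{i\xi\cdot\theta}$, $\xi\in\mathbb Z^n$, and identify $d\ol z_j$ with $ds_j$. On the mode $\xi$, the operator $\db$ becomes $\frac12e^{\xi\cdot s}\circ d\circ e^{-\xi\cdot s}$ on $\omega$. Since $d$ has closed range in $L^2(\omega)$, the non-zero spectrum of $\Box$ on this mode is at least $e^{-C(1+|\xi|)}$.

For $q\geq1$ we have $B^{(q)}=0$, because $\omega$ is contractible. For $q=0$, the point $p$ is an extension point by Bochner's tube theorem. In both cases $\tr B^{(q)}(x,x)\leq C$ near $p$.

Let $\lambda$ be small and put $L=c|\log\lambda|$ with $c$ small. On the modes $|\xi|\leq L$ the projections $B_{\leq\lambda}$ and $B$ agree. On the other modes we use $B_{\leq\lambda}\leq B_{\leq1}$ and $1\leq|\xi|^2/L^2$. This gives
\[
\tr B_{\leq\lambda}(x,x)\leq C+L^{-2}\sum_j\partial_{\theta_j}\partial_{\theta'_j}\tr B_{\leq1}(x,x')\big|_{x'=x}\leq C+CL^{-2}|\rho(x)|^{-n-3},
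\]
where the last step uses Theorem \ref{t-HM} and \eqref{e-phase}. For $\lambda$ bounded away from $0$, the asserted bound follows from $B_{\leq\lambda}\leq B_{\leq1}$. The last assertion of the theorem follows from $\tr\Pi(x,x)\geq c|\rho(x)|^{-n-1}$.
\end{proof}

\subsection{A pseudoconvex domain on which the expansion fails}
The base of the construction is the Levi flat disc bundle studied in \cite{DO85,Ad21}. We build over it a Hartogs domain which is strictly pseudoconvex at most points but still contains a flat ball bundle. That a double cover may carry only even functions is familiar from Rossi's example \cite{Ro65}.

\begin{proof}[Proof of Theorem \ref{t-counter}]
\emph{Step 1: a domain containing a flat ball bundle.}
Let $\Delta$ be the unit disc. Let $\Gamma\subset SU(1,1)$ be a lift of a torsion-free cocompact Fuchsian group. Use affine coordinates $(w,\xi)\in\C\times\C^{n-2}$ on $\mathbb{CP}^{n-1}$, and let $\gamma=\left(\begin{smallmatrix}a&b\\ \ol b&\ol a\end{smallmatrix}\right)\in\Gamma$ act on $\Delta\times\mathbb{CP}^{n-1}$ by
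\[
(z,w,\xi)\mapsto\Big(\frac{\ol az+\ol b}{bz+a},\ \frac{aw+b}{\ol bw+\ol a},\ \frac{\xi}{\ol bw+\ol a}\Big).
\]
The quotient $Y$ is the projectivization of a flat vector bundle over a compact Riemann surface $Z$, so $Y$ is projective. The functions $|\xi|^2/(1-|w|^2)$ and
\[
r=\frac{(1-|z|^2)(1-|w|^2)}{|1-zw|^2}
\]
are invariant under all of $SU(1,1)$.

We claim that $\psi=-\log(1-|w|^2)-r$ is strictly plurisubharmonic on $\Delta^2$. Its complex Hessian is invariant, so we may take $z=0$, where $r=1-|w|^2$. In the frame $\partial_z$, $(1-|w|^2)\partial_w$, the Hessian of $-\log r$ is the identity, and $\partial\log r=(w,-\ol w)$. Hence the Hessian of $\psi$ is
\[
\begin{pmatrix}r^2&rw^2\\ r\ol w^2&1+r^2\end{pmatrix}.
\]
Its determinant is $r^2(1+r^2)-r^2(1-r)^2=2r^3>0$, which proves the claim. Define
\[
\Omega=\{|w|<1,\ |\xi|^2e^{\psi}<1\}/\Gamma\subset Y.
\]

Locally over $Z$, a defining function of $\Omega$ is $|w|^2+|\xi|^2e^{-r}-1$. It is real analytic near the closure, and its differential along the fibres does not vanish on the boundary. By the claim, $\partial\Omega$ is strictly pseudoconvex where $\xi\neq0$. The function $-\log r-\log(1-|\xi|^2e^\psi)$ is a strictly plurisubharmonic exhaustion, so $\Omega$ is Stein. Since $r\geq0$, every fibre of $\Omega$ contains the $\Gamma$-invariant ball $\Bb=\{|w|^2+|\xi|^2<1\}$.

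\emph{Step 2: a double cover.}
Let $\varpi:Z'\to Z$ be a connected double cover with $m$ ramification points, where $m$ is even and will be chosen large. Let $M'=Z'\times_ZY$, and let $M\subset M'$ be the preimage of $\Omega$. Denote by $\sigma$ the covering involution, and by $D$ its fixed divisor, which consists of $m$ fibres.

The manifold $M'$ is projective, and $M$ is a Stein domain with real analytic boundary. The boundary is strictly pseudoconvex on the dense set $\{\xi\neq0\}\setminus D$, and hence pseudoconvex everywhere. It is not strictly pseudoconvex at points of $D$, since the Levi form vanishes there in the direction of $Z'$.

\emph{Step 3: for large $m$, an $L^2$ holomorphic function on $M$ which vanishes on $D$ is zero.}
A Hermitian metric on $Y$ induces volume forms $e^{-g(z,w,\xi)}dv(w,\xi)$ on the fibres, where $dv$ is Lebesgue measure. Under $\Gamma$, the function $g$ changes by a function independent of $z$. By compactness there is a K\"ahler form $\omega$ on $Z$ such that $i\partial_z\db_zg\leq\omega$ for all $(w,\xi)\in\ol\Bb$. This form does not depend on $m$.

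Let $f\not\equiv0$ be holomorphic and square integrable on $M$, with $f|_D=0$. Locally, $z'\mapsto f(z',\cdot)$ is a holomorphic map into $L^2(\Bb)$. So
\[
\nu(z')=\int_\Bb|f(z',w,\xi)|^2e^{-g}\,dv
\]
is a well defined smooth function on $Z'$, and it vanishes on no open set. Write locally $\varpi^*\omega=i\partial\db h$. For each $(w,\xi)$, the function $|f|^2e^{h-g}$ has a subharmonic logarithm in $z'$. This property is preserved by integration, so $i\partial\db\log\nu+\varpi^*\omega$ is a positive measure on $Z'$. Its total mass is $2\int_Z\omega$.

At a ramification point $z'=0$, the same argument applies to $f/z'$. So the measure has an atom of mass at least $2\pi$ there. Hence $\pi m\leq\int_Z\omega$, which is false for large $m$.

\emph{Step 4: conclusion.}
The $L^2$ holomorphic sections of $E=\mathcal O(-D)$ are $L^2$ holomorphic functions vanishing on $D$. This proves (2).

For (1), take first a $\sigma$-invariant metric on $M'$ and the constant metric on $E=\C$. If $f$ is holomorphic and $\norm f=1$, then $f-f\circ\sigma$ vanishes on $D$, so $f=f\circ\sigma$. Let $p$ be a strictly pseudoconvex point. Since $\sigma(p)\neq p$, we may arrange that $\Bb_1\cap\sigma(\Bb_1)=\emptyset$. Then $\norm f^2_{L^2(\Bb_1\cap M)}\leq\frac12$. If $\ell$ is evaluation at $x\in W\cap M$, Lemma \ref{l-loc} and \eqref{e-kappa} give
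\[
|f(x)|\leq|(f|u_\ell)|+C\leq\big(\tfrac12\Pi(x,x)+C\big)^{1/2}+C.
\]
Taking the supremum over $f$, we obtain $\limsup_{x\to p}B^{(0)}(x,x)/\Pi(x,x)\leq\frac12$. So the expansion fails at $p$. By Corollary \ref{c-metric}, it fails for all other metrics too.
\end{proof}

\end{document}
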